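\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\DeclareMathOperator{\KR}{KR}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hw}{hw}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\hS}{\widehat{\mathbb{S}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tC}{^{tC_2}}

\title{Real $K$-theory of the sphere spectrum\\ and the Gromoll filtration of Milnor and Kervaire spheres}
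\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The real algebraic $K$-groups $\KR_{p,q}(\bS)$ of the sphere spectrum map to the surgery obstruction groups $L_{p-q}(\Z)$. We compute the image whenever $p-q\not\equiv14\pmod{16}$, using the cyclotomic trace and the involution on stable $K$-theory at the prime $2$. As a consequence we determine the Gromoll filtration, in the concordance stable range, of every homotopy sphere of dimension $n\not\equiv13\pmod{16}$ that bounds a parallelizable manifold. The Kervaire sphere has filtration exactly $2$ if $n\equiv1\pmod 8$ and exactly $6$ if $n\equiv5\pmod{16}$. The $m$-th multiple of the Milnor sphere has filtration exactly the Radon--Hurwitz number $\rho(2m)$. The $m$-th multiple of an arbitrary homotopy sphere lies at least this deep.
\end{abstract}

\section*{Introduction}

Real algebraic $K$-theory, due to Hesselholt and Madsen, is a $C_2$-spectrum $\KR$. Its underlying spectrum is $K$-theory and, by \cite{CDH}, its geometric fixed points are $L$-theory. Dotto \cite{Dotto} began the development of trace methods for it, by identifying stable real $K$-theory with real topological Hochschild homology when $2$ is invertible. The calculations one most wants from such methods are at the prime $2$. For geometric purposes the first ring to consider is the sphere spectrum $\bS$, whose real $K$-theory controls automorphisms of manifolds by the work of Weiss and Williams \cite{WW3}.

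This paper carries out such a calculation and applies it to the filtration
\[\Theta_n=\Gamma^n_1\supset\Gamma^n_2\supset\Gamma^n_3\supset\cdots\]
of the group of homotopy spheres introduced by Gromoll \cite{Gromoll}. A sphere lies in $\Gamma^n_j$ if it can be glued from two discs by a diffeomorphism of $D^{n-1}$ that preserves $j-1$ coordinates. Let $\rho$ be the Radon--Hurwitz function, so that $\rho(2m)=2,4,8,9,10,12,16,\dots$ for $m=1,2,4,8,16,32,64,\dots$.

Our main results are Theorems \ref{mainKR} and \ref{mainGromoll}. The first computes the image of the geometric fixed point map
\[\KR_{p,q}(\bS)\longrightarrow L_{p-q}(\Z)\]
for $p-q\not\equiv14\pmod{16}$. It is the analogue for real $K$-theory of Landweber's theorem \cite{Landweber} on the equivariant sphere. The second says that for $n\geq4j+5$
\[\begin{array}{lcll}
\Sigma_{\mathrm{Kervaire}}\in\Gamma^n_j&\Longleftrightarrow&j\leq2&\mbox{ if }n\equiv1\pmod8,\\
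\Sigma_{\mathrm{Kervaire}}\in\Gamma^n_j&\Longleftrightarrow&j\leq6&\mbox{ if }n\equiv5\pmod{16},\\
m\cdot\Sigma_{\mathrm{Milnor}}\in\Gamma^n_j&\Longleftrightarrow&j\leq\rho(2m)&\mbox{ if }n\equiv3\pmod4,
\end{array}\]
and that $m\cdot\Theta_n\subset\Gamma^n_j$ whenever $j\leq\rho(2m)$, in all dimensions of this range.

Cerf \cite{Cerf} proved that $\Gamma^n_2=\Theta_n$. Particular spheres deep in the filtration were constructed by Antonelli, Burghelea and Kahn \cite{ABK}, by Burghelea and Lashof \cite{BL}, and by Crowley, Schick and Steimle \cite{CSS}. The closest earlier work is that of Weiss \cite{Weiss86,Weiss93}, who bounded the filtration of Milnor spheres from above. The idea of detecting the signature in the Tate construction of topological $K$-theory is his. The group $\Gamma^n_3$ is studied further in \cite{Wang}, and our case $j=3$ overlaps with these papers. As far as we know, the exact values above were not known beyond such low filtrations.

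The proof has three parts.
\begin{itemize}
\item In \S\ref{secexp} we bound the exponent of the Tate construction of the truncated Whitehead spectrum, for an arbitrary involution. The inputs are Rognes' calculations \cite{Rognes} and the Mahowald invariants of the powers of $2$.
\item In \S\ref{secsig} we show that the map from $K(\bS)$ to Atiyah's Real $K$-theory factors equivariantly through stable $K$-theory. This makes the signature obstruction sharp. The resulting map from the Whitehead spectrum to a suspension of $ko$ has non-equivariant relatives in \cite{Bokstedt} and \cite{Rognes}.
\item In \S\ref{secarf} we express the Arf invariant in degrees $2$ and $6$ by forms of rank one, by an algebraic version of the surgery kernel construction. We then propagate the answer by a periodicity theorem for the truncations of $\bS$.
\end{itemize}
We use the classical Dundas--McCarthy theorem, but not the real version announced by Harpaz, Nikolaus and Shah.

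We do not determine the filtration outside the stable range, nor that of the Kervaire spheres of dimension $n\equiv13\pmod{16}$. This residue class contains the dimensions $2^k-3$, $k\geq4$, of the Kervaire invariant problem.

\section{Review of real $K$-theory and of the Whitehead spectrum}

\subsection{The Tate filtration}

A \textbf{spectrum with involution} is a spectrum with a Borel action of $C_2$. The spectra $\bS$, $ko$ and $H\F_2$ carry the trivial action. As in \cite{Dotto}, $S^{p,q}$ is the representation sphere of dimension $p$ with $q$ sign coordinates, and we allow all integers $p,q$. Put $\pi_{p,q}X=\pi_0(S^{-p,-q}\wedge X)^{hC_2}$. There are natural maps
\[u\colon\pi_{p,q}X\longrightarrow\pi_pX\ ,\qquad\varphi\colon\pi_{p,q}X\longrightarrow\pi_{p-q}X\tC\]
The first forgets the action. The second is the canonical map to the Tate construction, on which the inclusion $a\colon S^{0,0}\rightarrow S^{1,1}$ is an equivalence. Thus $\varphi(aw)=\varphi(w)$. The cofiber sequence $C_{2+}\rightarrow S^{0,0}\rightarrow S^{1,1}$ shows that $w$ is divisible by $a$ if and only if $u(w)=0$.

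\begin{defn}
The \textbf{filtration} $|x|$ of $x\in\pi_NX\tC$ is the supremum of the integers $p$ such that $x\in\varphi(\pi_{p,p-N}X)$.
\end{defn}

\begin{lemma}\label{filt}
For $x\in\pi_NX\tC$ the following are equivalent.
\begin{enumerate}
\item $|x|\geq p$.
\item $x$ maps to zero in $\pi_{N-1}(S^{N-p,N-p}\wedge X)_{hC_2}$.
\item $x$ maps to zero in $\pi_N(\tau_{<p}X)\tC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=S^{N-p,N-p}\wedge X$. Then $\pi_NY^{hC_2}=\pi_{p,p-N}X$ and $Y\tC\simeq X\tC$, so the norm sequence of $Y$ shows that 1 and 2 are equivalent. Replacing $X$ by $\tau_{<p}X$ does not change $\pi_{N-1}Y_{hC_2}$, and it makes $\pi_NY^{hC_2}$ vanish. Hence 2 and 3 are equivalent.
\end{proof}

Equivariant maps do not decrease filtration. If $X$ is bounded below and of finite type, then $X\tC$ is $2$-complete, and it depends only on the $2$-completion of $X$, as does its filtration.

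The \textbf{Radon--Hurwitz number} of $m=2^{4b+c}\cdot\mathrm{odd}$, with $0\leq c\leq3$, is $\rho(m)=8b+2^c$. Let $c(j)$ be the number of integers $0<i<j$ congruent to $0,1,2$ or $4$ modulo $8$. Then $j\leq\rho(m)$ if and only if $2^{c(j)}$ divides $m$.

\subsection{Real $K$-theory}

For a connective commutative ring spectrum $R$, let $\KR(R)$ be the real $K$-theory of finite $R$-modules with the quadratic Poincar\'e structure $Q^q$. We refer to \cite{CDH} for its construction and for the following facts.

It is a genuine $C_2$-spectrum. The underlying spectrum is $K(R)$ with the duality involution, and the geometric fixed points are the quadratic $L$-spectrum $L(R)\simeq L(\pi_0R)$. In particular there is a natural map
\[\Xi\colon L(R)\longrightarrow K(R)\tC\]
Replacing $Q^q$ by $\Sigma Q^q$ replaces $\KR(R)$ by $S^{0,-1}\wedge\KR(R)$.

Put $\KR_{p,q}(R)=[S^{p,q},\KR(R)]^{C_2}$, and $|x|=|\Xi x|$ for $x\in L_N(R)$. By the isotropy separation sequence and \ref{filt}, $x$ is in the image of $\KR_{p,p-N}(R)$ if and only if $|x|\geq p$.

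The group $L_N(\bS)=L_N(\Z)$ is zero for odd $N$. For even $N$ it has a generator $x_N$. If $N\equiv0\pmod4$ this has infinite order and signature $8$. If $N\equiv2\pmod4$ it has order $2$ and Arf invariant one. The following is our main algebraic result.

\begin{theorem}\label{mainKR}
The following hold in $L_N(\bS)$, for all integers $N$ and $m\geq1$.
\begin{enumerate}
\item If $N\equiv0\pmod4$, then $|m\cdot x_N|=\rho(2m)+1$.
\item If $N\equiv2\pmod8$, then $|x_N|=3$.
\item If $N\equiv6\pmod{16}$, then $|x_N|=7$.
\end{enumerate}
\end{theorem}

The proof occupies the next three sections. We will need the following periodicity.

\begin{lemma}\label{period}
Suppose that $S^{b,b}\wedge R\simeq S^{b,0}\wedge R$ as $R$-modules with involution. Then $\KR(R)\simeq S^{0,-2b}\wedge\KR(R)$.
\end{lemma}

\begin{proof}
We have $Q^q(M)=B(M)_{hC_2}$, where $B(M)=\hom_R(M\wedge_RM,R)$ is an $R$-module with involution. Hence, naturally in $M$,
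\[Q^q(\Sigma^{-b}M)\simeq(S^{b,0}\wedge S^{b,b}\wedge B(M))_{hC_2}\simeq\Sigma^{2b}Q^q(M)\]
Thus $\Sigma^{-b}$ is an equivalence between the Poincar\'e categories defined by $\Sigma^{2b}Q^q$ and by $Q^q$.
\end{proof}

\begin{cor}\label{periodarf}
For $x_N\in L_N(\bS)$ with $N\equiv2\pmod4$, the number $\min\{|x_N|,4\}$ depends only on $N$ modulo $8$, and $\min\{|x_N|,8\}$ depends only on $N$ modulo $16$.
\end{cor}

\begin{proof}
Let $(b,r)$ be $(4,3)$ or $(8,7)$, and let $R=\tau_{<r}\bS$. Since $\bS\rightarrow R$ is $r$-connected, $\tau_{\leq r}K(\bS)\simeq\tau_{\leq r}K(R)$. Also $L(\bS)\simeq L(R)$. By \ref{filt} we may therefore compute $\min\{|x_N|,r+1\}$ over $R$.

The sum of $b$ copies of the tautological line bundle is trivial on $\R P^r$. Since $BGL_1R$ has no homotopy above degree $r$, the map $\R P^\infty\rightarrow BGL_1R$ defined by this bundle is null. So \ref{period} applies. It gives a filtration preserving isomorphism $L_N(R)\cong L_{N-2b}(R)$ between groups of order two.
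\end{proof}

\subsection{Stable $K$-theory and the Whitehead spectrum}

For a pointed space $Z$, let $K(R;Z)$ be the $K$-theory of the colimit over $Z$ of the constant diagram at the stable $\infty$-category of finite $R$-modules. This colimit inherits a duality, so $K(R;-)$ is a functor to spectra with involution. For connected $Z$ its value is $K(R[\Omega Z])$. Let $\widetilde K(R;-)$ be the reduced functor. The \textbf{trace} to stable $K$-theory is the equivariant map
\[\tr\colon K(R)=\widetilde K(R;S^0)\longrightarrow\colim_n\Omega^n\widetilde K(R;S^n)=K^S(R)\]
The standard self-duality of $R$ makes the unit $\bS\rightarrow K(R)$ equivariant. We write $\hS$ for the $2$-completion of $\bS$.

\begin{prop}\label{retraction}
The composite $\bS\rightarrow K(R)\rightarrow K^S(R)$ is an equivalence for $R=\bS$, and a $2$-adic equivalence for $R=\hS$.
\end{prop}

\begin{proof}
The first claim is Waldhausen's theorem \cite{Wald87}. For $n\geq2$ the map $R[\Omega S^n]\rightarrow R$ is an isomorphism on $\pi_0$. By \cite{Dundas}, $\widetilde K(R;S^n)$ then agrees $2$-adically with the corresponding relative $\TC$. The latter depends $2$-adically only on the $2$-completion of $R$. Hence $K^S(\bS)\rightarrow K^S(\hS)$ is a $2$-adic equivalence.
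\end{proof}

This gives an equivariant splitting $K(\bS)\simeq\bS\vee\Wh$. Here $\Wh$ is both the fiber of the trace and the cofiber of the unit, and its underlying spectrum is the smooth Whitehead spectrum of a point. Put
\[W=S^{-1,-1}\wedge\Wh\]
We identify $W\tC$ with $\Wh\tC$, and write $|x|_W$ for the filtration in $W\tC$ of the image of $x\in L_N(\bS)$.

\begin{lemma}\label{notrace}
The $\bS\tC$-component of $\Xi x$ is zero for every $x\in L_N(\bS)$. Therefore $|x|=|x|_W+1$.
\end{lemma}

\begin{proof}
By Lin's theorem \cite{Lin}, $\bS\tC\simeq\hS$. The $2$-localization of $L(\Z)$ is a wedge of suspensions of $H\Z_{(2)}$ and $H\F_2$ \cite{TW}. The function spectrum $F(H\F_2,\hS)$ is contractible \cite{Margolis}, and hence so is the $2$-complete spectrum $F(H\Z_{(2)},\hS)$.
\end{proof}

Let $G$ be the monoid of self-equivalences of $\bS$, and $SG$ its identity component.

\begin{theorem}[\cite{Wald82}, \cite{Rognes}]\label{hw}
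The spectrum $W$ is $1$-connected and of finite type. There is a map of spaces $\hw\colon G/O\rightarrow\Omega^\infty W$ which is $8$-connected at the prime $2$. Its restriction to $G$ is, up to sign, the loop of $BG\rightarrow\Omega^\infty K(\bS)\rightarrow\Omega^\infty\Wh$.
\end{theorem}

We recall from \cite{MM} that $G/O\simeq BSO\times\operatorname{cok}J$ at the prime $2$. The non-zero homotopy groups of $G/O$ in degrees at most $8$ are
\[\pi_2=\Z/2\ ,\quad\pi_4=\Z\ ,\quad\pi_6=\Z/2\ ,\quad\pi_8=\Z\oplus\Z/2\]
The groups $\pi_2$ and $\pi_6$ are generated by the images of $\eta^2$ and $\nu^2$ in $\pi_*G$. The infinite cyclic summands come from $BSO$, and the first $k$-invariant is non-zero.

\section{An exponent theorem for the Tate construction}\label{secexp}

\subsection{Statement and low degrees}

In this section $X$ is any spectrum with involution whose underlying spectrum is that of $W$. We do not assume that the involutions agree. All spectra are completed at $2$.

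\begin{theorem}\label{exponent}
Let $Y$ be $X$ or one of its Postnikov truncations. Then $|my|\geq\rho(2m)$ for all $y\in\pi_*Y\tC$ and $m\geq1$. In particular $m$ annihilates $\pi_*(\tau_{<j}X)\tC$ whenever $j\leq\rho(2m)$.
\end{theorem}

We first treat the truncations below degree $8$.

\begin{lemma}\label{lowdeg}
There is an integer $N_0$ such that $\pi_N(\tau_{\leq4}X)\tC$ has order $4,2,2,1$ for $N-N_0\equiv0,1,2,3\pmod4$ respectively. Moreover $4$ annihilates $\pi_*(\tau_{\leq6}X)\tC$.
\end{lemma}

\begin{proof}
Smashing with $S^{0,b}$ preserves the underlying spectrum and shifts the Tate construction, so we are free to do so. Taking $b=1$ if necessary, we may assume that the action on $\pi_4X=\Z_2$ is trivial.

The $k$-invariant of $Z=\tau_{\leq4}X$ lies in $H^5(BC_{2+}\wedge\Sigma^2H\F_2;\Z_2)$. This group is annihilated by $2$. It is therefore spanned by the integral Bocksteins of $\Sq^2\iota$, $t\Sq^1\iota$ and $t^2\iota$, where $\iota$ is the fundamental class and $t$ generates $H^1(BC_2;\F_2)$. The last two classes add up to $\Sq^1(t\iota)$, so they have the same Bockstein. The underlying $k$-invariant is non-zero by \ref{hw}. Hence the equivariant one is $\beta(\Sq^2\iota+\epsilon t^2\iota)$ for some $\epsilon\in\F_2$. Smashing with $S^{0,2}$ changes $\epsilon$, by the Cartan formula for the Thom class. We may thus assume $\epsilon=0$. Then $Z$ is $\tau_{\leq4}bso$ with the trivial action, where $bso=\tau_{\geq2}ko$. We prove the lemma with $N_0=0$.

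The group $\pi_N(\Sigma^2H\F_2)\tC$ is $\Z/2$, generated by $t^{2-N}$. The group $\pi_N(\Sigma^4H\Z_2)\tC$ is $\Z/2$ for even $N$ and zero for odd $N$. The boundary map sends $t^{2-N}$ to
\[\beta\Sq^2t^{2-N}=\binom{2-N}{2}\beta(t^{4-N})\]
which is non-zero exactly when $N\equiv3\pmod4$. This gives the stated orders. It also shows that $\pi_NZ\tC\rightarrow\pi_N(\Sigma^2H\F_2)\tC$ is onto for $N\equiv1\pmod4$.

Since $\pi_5X=0$ and $\pi_6X=\Z/2$, the group $\pi_N(\tau_{\leq6}X)\tC$ has order at most $4$ unless $N\equiv0\pmod4$. For this last case, consider the $k$-invariant $Z\rightarrow\Sigma^7H\F_2$, an element of $\bigoplus_it^iH^{7-i}(Z;\F_2)$. In degrees at most $7$ the cohomology of $Z$ is that of $bso$, which is generated by $\iota$ over the Steenrod algebra \cite{Stong}. The $k$-invariant therefore factors through an equivariant map $\Sigma^2H\F_2\rightarrow\Sigma^7H\F_2$. If $P$ is the fiber of this map, then
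\[\tau_{\leq6}X\simeq Z\times_{\Sigma^2H\F_2}P\]
By the Mayer--Vietoris sequence and the surjectivity in degree $N+1$, the group $\pi_N(\tau_{\leq6}X)\tC$ injects into $\pi_NZ\tC\oplus\pi_NP\tC$. Both summands have order at most $4$.
\end{proof}

\subsection{Multiplication by the Landweber classes}

For $i\geq1$, put $r(i)=\rho(2^{i-1})$ if $i\equiv1,2\pmod4$, and $r(i)=\rho(2^{i-1})-1$ if $i\equiv0,3\pmod4$. The next result is the calculation of the Mahowald invariant of $2^i$ from \cite{MR}, in the equivariant form of \cite{BG}. See also \cite{Landweber} and \cite[\S1.2]{BHZ}.

\begin{theorem}\label{landweber}
There are classes $\gamma_i\in\pi_{r(i),r(i)}\hS$ with $\varphi(\gamma_i)=2^i$. For $i\equiv0,3\pmod4$ they can be chosen so that $u(\gamma_i)$ is the element $\alpha_i$ of order two in the image of $J$.
\end{theorem}

The class $\alpha_i$ is divisible by $2$. It is obtained from $\eta^3$ or from $8\sigma$ by iterating the Adams periodicity operator (cf. \cite{DM}).

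\begin{lemma}\label{product}
For $i\equiv0,3\pmod4$, the class $\alpha_i$ annihilates $\pi_8X$.
\end{lemma}

\begin{proof}
We first recall why $\alpha_i$ is the stabilization of a map $\alpha'\colon S^{8+r(i)}\rightarrow S^8$. Both $\eta^3$ and $8\sigma$ come from elements of order two in the homotopy of $S^8$; for $8\sigma$ use the generator of $\pi_{12}S^5=\Z/2$ \cite{Toda}. These elements extend over mod $2$ Moore spaces with bottom cell in dimension $11$ and $15$. By the suspension theorem, the Adams self-map and its iterates exist unstably with these Moore spaces as targets. Composing with such an iterate and restricting to the bottom cell gives $\alpha'$. The choice of extension does not affect the stable class: two choices differ by the product of a multiple of $2$ with an element of $\pi_4\bS$ or $\pi_8\bS$, and these groups are annihilated by $2$.

By \ref{hw}, the $\Z_2$-module $\pi_8X$ is generated by a class $y_1$ that factors through a map of spaces $BSO\rightarrow\Omega^\infty X$, and a class $y_2$ with $2y_2=0$. We have $y_2\alpha_i=0$ since $\alpha_i$ is divisible by $2$. The product $y_1\alpha_i$ is the composite $y_1\circ\alpha'$. It comes from $\pi_{8+r(i)}BSO$, which is zero because $r(i)\equiv3\pmod4$.
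\end{proof}

\begin{proof}[Proof of \ref{exponent}]
We may assume $m=2^e$, and we use \ref{filt}. We have $|y|\geq2$ because $Y$ is $1$-connected, and $|2y|\geq4$ because $\tau_{<4}X=\Sigma^2H\F_2$. Since $\tau_{<8}X=\tau_{\leq6}X$, Lemma \ref{lowdeg} gives $|4y|\geq8$. This proves the cases $e\leq2$.

Let $e=i+2$ with $i\geq1$, and choose $w\in\pi_{8,*}Y$ with $\varphi(w)=4y$. Then $\varphi(\gamma_iw)=2^ey$, so that $|2^ey|\geq8+r(i)$. If $i\equiv0,3\pmod4$, then $u(\gamma_iw)=\alpha_iu(w)$ vanishes by \ref{product}, as $\pi_8Y$ is $\pi_8X$ or zero. In this case $\gamma_iw$ is divisible by $a$, and $|2^ey|\geq9+r(i)$. In all cases
\[|2^ey|\geq8+\rho(2^{i-1})=\rho(2^{e+1})\qedhere\]
\end{proof}

\section{The trace and the signature}\label{secsig}

In this section all $K$-theory spectra are completed at $2$, and $ku$ and $KU$ carry the action of complex conjugation. Passing from discrete to topological vector spaces defines compatible equivariant maps $K(\R)\rightarrow ko$ and $K(\C)\rightarrow ku$. Indeed, duality acts on matrices by inverse transpose, which is the identity on $O(n)$ and conjugation on $U(n)$. We obtain equivariant maps
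\[K(\bS)\stackrel{\lambda}{\longrightarrow}ko\stackrel{c}{\longrightarrow}ku\]

\subsection{Linearization factors through stable $K$-theory}

\begin{theorem}\label{factor}
The restriction of $c\circ\lambda$ to $\Wh$ is equivariantly null. Equivalently, $c\circ\lambda$ is the trace $K(\bS)\rightarrow\hS$ followed by the unit of $ku$.
\end{theorem}

The point of the proof is that $c\circ\lambda$ extends over $K(\hS)$, which is computed by $\TC$. Let $V$ be the cofiber of the unit $\hS\rightarrow K(\hS)$, and let $E=F(V,KU)$ with the conjugation action. The next proof uses the cyclotomic trace only as a map of spectra, with no reference to an involution on $\TC$.

\begin{lemma}\label{KUofV}
The groups $\pi_0E$ and $\pi_2E$ are zero. The group $\pi_1E$ is torsion free, and the involution acts trivially on it.
\end{lemma}

\begin{proof}
By \cite{HM}, the map $K(\Z_2)\rightarrow\TC(\Z_2)$ is the connective cover, with cofiber $\Sigma^{-1}H\Z_2$. By \cite{Dundas}, the map $K(\hS)\rightarrow\TC(\hS)$ has the same cofiber. Moreover
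\[\TC(\hS)\simeq\TC(\bS)\simeq\bS\vee\Sigma\C P^\infty_{-1}\]
$2$-adically, and the first summand is the unit \cite{BHM,Rognes}. This gives a cofiber sequence
\[V\longrightarrow\Sigma\C P^\infty_{-1}\longrightarrow\Sigma^{-1}H\Z_2\]
Since $H\F_2$ is $KU$-acyclic, $E\simeq F(\Sigma\C P^\infty_{-1},KU)$. Hence $E$ has no even homotopy, and $\pi_1E\cong\Z_2[[\xi]]\cdot U$, where $U$ is the Thom class.

We claim that a map $f\colon\Sigma V\rightarrow KU$ is determined by the homomorphisms
\[f_*\colon\pi_{2i-1}V[1/2]\longrightarrow\pi_{2i}KU[1/2]\ ,\qquad i\geq1\]
If $f$ corresponds to $g(\xi)U$, these homomorphisms are given by the coefficients of $y^{i-1}$ in its Chern character $g(e^y-1)/(e^y-1)$. If they all vanish, the Chern character is $b/y$ for some $b\in\Z_2$, that is $g(\xi)\log(1+\xi)=b\xi$. Both series converge at $\xi=-2$, and $\log(-1)=0$. So $b=0$ and $g=0$, which proves the claim.

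By \cite{Dundas}, the fiber of $K(\hS)\rightarrow K(\Z_2)$ is also the fiber of $K(\bS)\rightarrow K(\Z)$, whose homotopy groups are finite. Hence $\pi_{2i-1}V[1/2]\cong\pi_{2i-1}K(\Z_2)[1/2]$, compatibly with the duality. For $i=1$ this group is generated by units, on which the duality acts by inversion. For $i\geq2$, Galois descent identifies it with $H^1(\mathbb{Q}_2;\mathbb{Q}_2(i))$ \cite{RW}. The descent spectral sequence is natural for the duality, which changes the sign of the Bott element over the algebraic closure. So the duality acts by $(-1)^i$ for every $i\geq1$.

Conjugation acts on $\pi_{2i}KU$ by the same sign. Therefore $f$ and its conjugate induce the same homomorphisms, and they are homotopic by the claim.
\end{proof}

\begin{proof}[Proof of \ref{factor}]
Choose an embedding of abstract rings $\Z_2\rightarrow\C$. By naturality, $c\circ\lambda$ is the equivariant composite
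\[K(\bS)\longrightarrow K(\hS)\longrightarrow K(\Z_2)\longrightarrow K(\C)\longrightarrow ku\]
The first map sends $\Wh$ to the fiber of the trace of $K(\hS)$, which is $V$ by \ref{retraction}. Since $V$ is connective, it suffices to show that every equivariant map $V\rightarrow KU$ is null, that is, $\pi_{0,0}E=0$.

Let $f\in\pi_{0,0}E$, and restrict it to the $2$-skeleton $S^2$ of $EC_2$. The restriction lies in a group filtered by subquotients of $H^s(\R P^2;\pi_sE)$ for $0\leq s\leq2$. These vanish by \ref{KUofV}; for $s=1$ the group is $\hom(C_2,\pi_1E)$. The cofiber sequence $S^2_+\rightarrow S^{0,0}\rightarrow S^{3,3}$ now shows that $f$ is divisible by $a^3$. But $E$ is a $KU$-module, and by Real Bott periodicity $a^3\in\pi_{-3,-3}KU\cong\pi_3KO=0$. Hence $f=0$.
\end{proof}

\subsection{Divisibility of the signature}

\begin{lemma}\label{kofilt}
Let $N\equiv0\pmod4$. Then $\pi_Nko\tC\cong\Z_2$, and an element of filtration at least $j\geq1$ is divisible by $2^{c(j)+1}$. The class $\lambda(\Xi x_N)$ is $8$ times a generator.
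\end{lemma}

\begin{proof}
The spin orientation gives $S^{4,4}\wedge ko\simeq S^{4,0}\wedge ko$, so for the first two claims we may take $N=0$. We have $\pi_{0,0}ko=\Z_2[\ell]/(\ell^2-1)$, where $\ell$ is the tautological line bundle. The map $\varphi$ is the quotient by the transfer $1+\ell$. An element of $\pi_{0,0}ko$ divisible by $a^j$ vanishes on $\R P^{j-1}$. By \cite{Adams} it is then a multiple of $2^{c(j)}(1-\ell)$, and $\varphi(1-\ell)=2$.

By Suslin's theorem \cite{Suslin}, $K(\R)\tC\simeq ko\tC$. The map $L_0(\R)\rightarrow\pi_0K(\R)\tC$ sends the generator $\langle1\rangle$ to the generator $1$. By \ref{period} with $b=2$, the map $L_N(\R)\rightarrow\pi_NK(\R)\tC$ sends generators to generators for every $N\equiv0\pmod4$. Finally, $x_N$ has signature $8$.
\end{proof}

\begin{proof}[Proof of \ref{mainKR}, part 1]
By \ref{notrace} we must show that $|mx_N|_W=\rho(2m)$. Theorem \ref{exponent} gives $|mx_N|_W\geq\rho(2m)$.

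For the other inequality, let $\widetilde\eta\colon S^{1,1}\rightarrow S^{0,0}$ be the stable class of the Hopf map with complex conjugation. It has degree $\pm2$ on fixed points, and its cofiber is $S^{-2,-1}\wedge\C P^2$. The tautological Real line bundle on $\C P^2$ defines an equivariant $ko$-linear map $ko\wedge S^{-2,-1}\wedge\C P^2\rightarrow ku$, which is an equivalence by Wood's theorem. Thus there is an equivariant cofiber sequence
\[S^{1,1}\wedge ko\stackrel{\widetilde\eta}{\longrightarrow}ko\stackrel{c}{\longrightarrow}ku\]
By \ref{factor}, the restriction of $\lambda$ to $\Wh$ lifts along $\widetilde\eta$. We obtain an equivariant map $\lambda'\colon W\rightarrow ko$ with $\lambda=\pm2\lambda'$ on $W\tC$.

By \ref{notrace} and \ref{kofilt}, $\lambda'$ sends the class of $x_N$ to $4$ times a generator. If $|mx_N|_W\geq j$, then \ref{kofilt} shows that $2^{c(j)+1}$ divides $4m$. This means that $j\leq\rho(2m)$.
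\end{proof}

\section{The Arf invariant}\label{secarf}

\subsection{Forms of rank one}

The category of finite spectra also carries the universal Poincar\'e structure $Q^u$ of \cite{CDH}. It has the same duality as $Q^q$, and there is a fiber sequence
\[Q^q(M)\longrightarrow Q^u(M)\longrightarrow F(M,\bS)\]
whose second map is called the \textbf{linear part}. There is a form $\langle1\rangle$ on $\bS$ whose linear part and bilinear form are both the identity. For $v\in\Omega^\infty\bS$ we write $\langle v\rangle$ for its multiple by $v$.

Poincar\'e objects for $Q^u$ define points of $\Omega^\infty K(\bS)^{hC_2}$, additively. On quadratic Poincar\'e objects, the resulting map to $\Omega^\infty K(\bS)\tC$ factors through $\Xi$.

\begin{prop}\label{rankone}
For every $\theta\in\pi_NSG$ with $N\geq1$ there is a class $w\in\pi_{N,0}W$ such that $u(w)=\pm\hw(\theta)$, and such that $\varphi(w)$ is in the image of $L_N(\bS)\rightarrow\pi_NW\tC$.
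\end{prop}

\begin{proof}
We first construct $w$. The space of spectra equivalent to $\bS$ is $BG$. Duality acts on it, and we take the homotopy fixed point $\langle1\rangle$ as base point. The cofiber sequence $C_{2+}\rightarrow S^{0,0}\rightarrow S^{1,1}$ gives a fiber sequence
\[\operatorname{Map}_*(S^{1,1},BG)^{hC_2}\longrightarrow BG^{hC_2}\longrightarrow BG\]
The family of forms $v\mapsto\langle v\rangle$ is a based map $SG\rightarrow BG^{hC_2}$ whose underlying object is constantly $\bS$. It therefore lifts to the fiber. The underlying loop of the lift at $v$ compares the self-dualities $\langle v\rangle$ and $\langle1\rangle$ of $\bS$, so it is $v^{\pm1}\in G\simeq\Omega BG$.

Precompose with $\theta$, and compose with the based equivariant map $BG\rightarrow\Omega^\infty\Wh$. This gives $w\in\pi_{N+1,1}\Wh=\pi_{N,0}W$, and $u(w)=\pm\hw(\theta)$ by \ref{hw}. By construction $\varphi(w)$ is the image of $\theta$ under
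\[\kappa\colon SG\longrightarrow\Omega^\infty\Wh\tC\ ,\qquad v\longmapsto\langle v\rangle\]

We now show that this image comes from quadratic forms. Let $(M,q)$ be a Poincar\'e object for $Q^u$, with bilinear form $b$. Since $b$ is non-degenerate, there is a contractible space of choices of a map $e\colon\bS\rightarrow M$ together with a homotopy from $b(e,-)$ to the linear part of $q$. The assignment $(M,q)\mapsto e^*q$ is a map of $E_\infty$-monoids to $\Omega^\infty Q^u(\bS)$, and it sends $\langle\pm1\rangle$ to $\langle\pm1\rangle$.

Suppose that $e^*q$ is non-degenerate. Then there is a natural orthogonal splitting
\[(M,q)\simeq(\bS,e^*q)\oplus(M',q')\]
where $M'$ is the fiber of $b(e,-)$. The linear part of $q'$ is canonically null, so $q'$ lifts naturally to a quadratic form.

Apply this to the family over $B\Sigma_{k+1}$ that sends a set $T$ with $k+1$ elements to $\bigoplus_T\langle1\rangle\oplus k\langle-1\rangle$. By additivity $e^*q=\langle v(T)\rangle$, where $v\colon B\Sigma_{k+1}\rightarrow SG$ is the Barratt--Priddy map translated by $-k$. The family $\bigoplus_T\langle1\rangle$ is null in $\Wh^{hC_2}$, because it factors through the unit. The splitting therefore shows that, up to a constant, $-\kappa\circ v$ factors through $\Omega^\infty L(\bS)$.

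For large $k$, the Barratt--Priddy--Quillen theorem says that $v$ is an isomorphism on stable homotopy groups in degree $N$. Since the targets are infinite loop spaces, we can evaluate this factorization on the stable class of $\theta$. Hence $\kappa_*\theta$ is in the image of $L_N(\bS)$.
\end{proof}

\subsection{The filtration of the Arf classes}

\begin{proof}[Proof of \ref{mainKR}, parts 2 and 3]
By \ref{periodarf} and \ref{notrace} it suffices to prove that $|x_N|_W=N$ for $N=2,6$. We complete $W$ at $2$.

We claim that $\pi_{N+1}(\tau_{<N}W)\tC=0$. For $N=2$ the truncation itself is zero. For $N=6$ it is $\tau_{\leq4}W$. By part 1 we have $|2x_0|_W=4$, so $2x_0$ is non-zero in $\pi_0(\tau_{\leq4}W)\tC$. This group thus has order $4$, and $N_0\equiv0\pmod4$ in \ref{lowdeg}. The same lemma gives $\pi_7(\tau_{\leq4}W)\tC=0$.

Apply \ref{rankone} to $\theta=\eta^2$ or $\theta=\nu^2$. By \ref{hw} we get $w\in\pi_{N,0}W$ such that $u(w)$ generates $\pi_NW=\Z/2$. In particular $|\varphi(w)|\geq N$. The image of $\varphi(w)$ in $\pi_N(\tau_{\leq N}W)\tC$ comes from the non-zero element of $\pi_N(\Sigma^NH\F_2)\tC$. By the claim, this group injects into $\pi_N(\tau_{\leq N}W)\tC$. So $|\varphi(w)|=N$ by \ref{filt}.

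Thus $\varphi(w)$ is a non-zero class in the image of $L_N(\bS)=\Z/2$. It must be the image of $x_N$.
\end{proof}

\section{The Gromoll filtration}

\subsection{Statement of the theorem}

\begin{defn}
The \textbf{Gromoll group} $\Gamma^n_j$ is the image of
\[\pi_{j-1}\Diff_\partial(D^{n-j})\longrightarrow\pi_0\Diff_\partial(D^{n-1})\cong\Theta_n\]
\end{defn}

Throughout we put $d=n-j$ and assume $d\geq5$. By Morlet's theorem \cite{BL,KS}, $\Gamma^n_j$ is the image of
\[\pi_n(\Top(d)/O(d))\longrightarrow\pi_n(\Top/O)\cong\Theta_n\]
The boundary map $\partial\colon L_{n+1}(\Z)\cong\pi_{n+1}(G/\Top)\rightarrow\Theta_n$ has image $bP_{n+1}$. The \textbf{Milnor sphere} is $\partial x_{n+1}$ for $n\equiv3\pmod4$, and the \textbf{Kervaire sphere} is $\partial x_{n+1}$ for $n\equiv1\pmod4$.

\begin{theorem}\label{mainGromoll}
Let $j,m\geq1$ and $n\geq4j+5$.
\begin{enumerate}
\item If $j\leq\rho(2m)$, then $m\cdot\Sigma\in\Gamma^n_j$ for every $\Sigma\in\Theta_n$.
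\item For $n\equiv3\pmod4$, the $m$-th multiple of the Milnor sphere lies in $\Gamma^n_j$ if and only if $j\leq\rho(2m)$.
\item For $n\equiv1\pmod8$, the Kervaire sphere lies in $\Gamma^n_j$ if and only if $j\leq2$.
\item For $n\equiv5\pmod{16}$, the Kervaire sphere lies in $\Gamma^n_j$ if and only if $j\leq6$.
\end{enumerate}
\end{theorem}

In particular, for $n\equiv3\pmod4$ and $j\geq2$ in this range, $\Theta_n/\Gamma^n_j$ has exponent exactly $2^{c(j)-1}$, and the Milnor sphere generates a cyclic direct summand of this order.

The next two subsections translate the problem into the Tate filtration. Both rest on the ideas of Weiss and Williams, cf. \cite[\S1.5, \S6]{WWsurvey}.

\subsection{Lifting homotopy spheres}

\begin{prop}\label{lifting}
There is a spectrum with involution $H$, with the same underlying spectrum as $W$, with the following property. For $n\geq4j+5$, the group $\Gamma^n_j$ is the kernel of a composite
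\[\Theta_n\longrightarrow\pi_n(\tau_{<j}H)\tC\longrightarrow\pi_{n-1}(S^{d,d}\wedge H)_{hC_2}\]
\end{prop}

\begin{proof}
Apply orthogonal calculus \cite{Weiss95} to the functor $A(U)=\Top(U)/O(U)$ of inner product spaces. Its first derivative $H$ is a spectrum with involution, with $e$-th space the homotopy fiber $A^{(1)}(\R^e)$ of $A(\R^e)\rightarrow A(\R^{e+1})$. For $e\geq5$ this space is $e$-connected, and its $(e+1)$-fold loop space is the smooth concordance space of $D^e$, compatibly with stabilization. By the stable parametrized $h$-cobordism theorem, the underlying spectrum of $H$ is $\Sigma^{-1}\Wh$; see \cite{Wald82,WJR,WWsurvey}.

The first Taylor approximation of $A$ sits in fiber sequences
\[\Omega^\infty(S^{e,e}\wedge H)_{hC_2}\longrightarrow T_1A(\R^e)\longrightarrow\Top/O\]
natural for the inclusions $\R^e\subset\R^{e+1}$. Let $\partial_e\colon\Theta_n\rightarrow\pi_{n-1}(S^{e,e}\wedge H)_{hC_2}$ be the boundary map. By naturality $\partial_d=a^d\partial_0$.

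Igusa's theorem \cite{Igusa} says that stabilization of concordance spaces is $k$-connected in dimensions at least $\max\{2k+7,3k+4\}$. Since $d\geq3j+5$, we can take $k=j-1$ in all dimensions $e\geq d$. Hence $A^{(1)}(\R^e)\rightarrow\Omega^\infty(S^e\wedge H)$ is $(e+j)$-connected for $e\geq d$. This is the map induced by $A\rightarrow T_1A$ on the homotopy fibers of the stabilization from $\R^e$ to $\R^{e+1}$. The two functors agree on $\R^\infty$, so $A(\R^d)\rightarrow T_1A(\R^d)$ is $n$-connected. It follows that $\Gamma^n_j=\ker\partial_d$.

Since $n-1=d+j-1$, the target of $\partial_d$ does not change when $H$ is replaced by $\tau_{<j}H$. So $\partial_d$ factors through $\pi_{n-1}(\tau_{<j}H)_{hC_2}$. This group is isomorphic to $\pi_n(\tau_{<j}H)\tC$, because $(\tau_{<j}H)^{hC_2}$ has no homotopy in degrees $n-1$ and $n$.
\end{proof}

\subsection{The obstruction in real $K$-theory}

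Let $\mathcal{S}(M)$ be the structure space of a closed topological $d$-manifold $M$, and $\widetilde{\mathcal{S}}(M)$ its block structure space. Let $\GW^{[-d]}(M)$ be the Grothendieck--Witt spectrum of finite spectra parametrized over $M$, with the quadratic structure twisted by the normal fibration and shifted by $-d$. For a point this is $\GW^{[-d]}(\bS)=(S^{0,d}\wedge\KR(\bS))^{C_2}$.

We use the following part of the main theorem of \cite{WW3}. The $LA$-spectra of that paper are identified with Grothendieck--Witt spectra in \cite[II, \S4.6]{CDH}.

\begin{theorem}[Weiss--Williams]\label{WW}
There is a map from $\mathcal{S}(M)$ to the infinite loop space of the fiber of the assembly map for $\GW^{[-d]}(M)$. Its composite with the map to the fiber of the $L$-theory assembly map is $\mathcal{S}(M)\rightarrow\widetilde{\mathcal{S}}(M)$, followed by the map of surgery theory.
\end{theorem}

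\begin{prop}\label{obstruction}
Let $N=n+1$ be even, $n\geq2j+2$ and $x\in L_N(\Z)$. If $\partial x\in\Gamma^n_j$, then $|x|\geq j+1$.
\end{prop}

\begin{proof}
Let $F(d)$ be the monoid of based self-equivalences of $S^d$. Consider the stabilization map from the fiber sequence
\[\Top(d)/O(d)\longrightarrow F(d)/O(d)\longrightarrow F(d)/\Top(d)\]
to the fiber sequence $\Top/O\rightarrow G/O\rightarrow G/\Top$. On total spaces it is $(2d-1)$-connected \cite{Haefliger}, and $N\leq2d-1$.

Lift $\partial x$ to $y\in\pi_n(\Top(d)/O(d))$. The image of $y$ in $\pi_n(F(d)/O(d))\cong\pi_n(G/O)$ is zero, so $y$ is the boundary of some $z\in\pi_N(F(d)/\Top(d))$. The stabilization of $z$ differs from $x$ by a class from $\pi_N(G/O)$, and this class lifts to $\pi_N(F(d)/O(d))$. After changing $z$ we may assume that it stabilizes to $x$.

Fiberwise one-point compactification turns $z$ into an element of $\pi_N\mathcal{S}(S^d)$. The normal fibration of $S^d$ is trivial, so the source of the assembly map is $S^d_+\wedge\GW^{[-d]}(\bS)$. Apply \ref{WW}, map to this source, and project to the top cell. We obtain a class in
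\[\pi_{N-d}\GW^{[-d]}(\bS)=\KR_{j+1,-d}(\bS)\]
It remains to show that its image in $L_N(\Z)$ is $\pm x$.

Since $S^d$ is simply connected, projection to the top cell identifies the fiber of the $L$-theory assembly map with $S^d\wedge\Omega^dL(\Z)$. Surgery theory thus gives an isomorphism $\pi_N\widetilde{\mathcal{S}}(S^d)\cong L_N(\Z)$. By \ref{WW}, it sends the block class of $z$ to the image we are computing. Stabilization gives a second isomorphism $\pi_N\widetilde{\mathcal{S}}(S^d)\cong\pi_N(G/\Top)$, by the stability theorem for block bundles in codimension at least three \cite{RS}. It sends the block class of $z$ to $x$. The groups are $\Z$ or $\Z/2$, so the two isomorphisms agree up to sign.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of \ref{mainGromoll}]
Part 1 follows from \ref{lifting} and from \ref{exponent} applied to $X=H$. It gives the ``if'' statements of parts 2 and 3. The three ``only if'' statements follow from \ref{obstruction} and \ref{mainKR}.

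For the ``if'' statement of part 4 we use the plumbing construction, as in \cite{ABK}. Write $n=4k+1$. The Kervaire sphere bounds the plumbing of two copies of the tangent disc bundle of $S^{2k+1}$. Since $2k+1\equiv3\pmod8$, this sphere has three independent vector fields. The clutching function can thus be represented by a compactly supported map $f\colon\R^{2k}\rightarrow SO(2k-2)\subset SO(2k)$.

By Milnor's description of the plumbing, the gluing diffeomorphism of the Kervaire sphere is the commutator of
\[(v,v')\longmapsto(v,f(v)v')\qquad\mbox{and}\qquad(v,v')\longmapsto(f(v')v,v')\]
on $\R^{2k}\times\R^{2k}$. It preserves four coordinates, so the Kervaire sphere lies in $\Gamma^n_5$. This settles the cases $j\leq5$.

For $j=6$, the obstruction $\partial_{n-6}$ from the proof of \ref{lifting} maps to $\partial_{n-5}$, which vanishes on the Kervaire sphere. The cofiber sequence $C_{2+}\rightarrow S^{0,0}\rightarrow S^{1,1}$ shows that its value then lies in a quotient of $\pi_5H$. This group has odd order by \ref{hw}, and the Kervaire sphere is annihilated by $2$. So the obstruction is zero.
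\end{proof}

We finish with a consequence for Euclidean bundles, in the spirit of the vector field problem.

\begin{cor}
Let $\xi$ be the stable topological bundle over $S^{4k}$ defined by a generator of $\pi_{4k}(G/\Top)$. If $m\geq1$ and $k\geq\rho(2m)+3$, the smallest rank of a Euclidean bundle that represents $m\xi$ is $4k-1-\rho(2m)$.
\end{cor}

\begin{proof}
Let $n=4k-1$, and let $j$ be $\rho(2m)$ or $\rho(2m)+1$, so that $n\geq4j+5$. If $m\xi$ lifts to $B\Top(d)$, the boundary of the lift in $\pi_n(\Top(d)/O(d))$ shows that $m\,\partial x_{4k}\in\Gamma^n_j$. Conversely, if $m\,\partial x_{4k}\in\Gamma^n_j$, the class $z$ in the proof of \ref{obstruction} lifts $m\xi$ to $B\Top(d)$. Now apply part 2 of \ref{mainGromoll}.
\end{proof}

\end{document}
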